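\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{fact}[teo]{Fact}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\title{Spin curves and linear series are unobstructed\\ in codimension linear in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the curves carrying an obstructed line bundle form a subset of codimension at least $(g-2)/3$ in $\M_g$. Every embedding of every curve outside this subset satisfies $H^1(N_C)=0$. This gives a strong form of Harris' conjecture on components of the Hilbert scheme of low codimension in moduli. It also shows that \emph{all} components of the locus $\Sp^r_g$ of spin curves have codimension $\binom{r+1}{2}$ for $g\geq 3\binom{r+1}{2}+2$, and that $\Sp^r_g$ is irreducible for $g\geq 10\binom{r+1}{2}+4$. These bounds have the optimal order of magnitude.
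\end{abstract}

\section{Introduction}

Let $\Sp_g$ be the moduli space of pairs $[C,L]$ formed by a smooth curve of genus $g\geq 3$ and a theta characteristic. Let $\Sp^r_g\subset\Sp_g$ be the locus where $h^0(L)-(r+1)$ is even and nonnegative. By Harris \cite{H1}, its components have codimension at most $\binom{r+1}{2}$. Benzo \cite{B1}, confirming a conjecture of Farkas \cite{Far}, constructed a component of exactly this codimension for $r\geq2$ and $g\geq\binom{r+2}{2}$, and later enlarged the range \cite{B2}. These constructions do not determine the dimension of $\Sp^r_g$, since there might be larger components. The general lower bound for the codimension, due to Teixidor \cite{Te}, is $2r-1$.

The same problem arises for arbitrary linear series. Harris conjectured that there is a function $\beta(g)$, growing linearly, such that every component of the Hilbert scheme of smooth curves whose image in $\M_g$ has codimension at most $\beta(g)$ has the expected dimension (\cite[pp.~142--143]{H2}; see \cite{Keem} for a recent discussion). Ballico and Fontanari \cite{BF} showed that $\beta(g)$ cannot exceed $g/2+2$. In the positive direction, Eisenbud and Harris \cite{EH3} and Edidin \cite{Ed} proved that Brill--Noether loci with $\rho\leq-2$, respectively with $\rho\leq -3$ and $g\geq12$, have codimension at least $2$, respectively $3$. Here $\rho=g-(r+1)(g-d+r)$.

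Both problems are governed by one linear map, which goes back to Arbarello and Cornalba \cite{AC}. For a line bundle $L$ on $C$, put $L'=\omega_C\otimes L^{-1}$ and consider the restriction to the doubled diagonal of $C\times C$,
$$\mu_L:H^0(L)\otimes H^0(L')\longrightarrow H^0\big((L\boxtimes L')|_{2\Delta}\big).$$
We call $L$ \emph{obstructed} if $\mu_L$ is not injective. Let $\Ob_g\subset\M_g$ be the closed set of curves carrying an obstructed line bundle, of any degree and with any number of sections. Our main result is the following.

\begin{teo}\label{main}
Every component of $\Ob_g$ has codimension at least $(g-2)/3$ in $\M_g$.
\end{teo}

The Gieseker--Petri theorem amounts to the statement that this codimension is positive. Theorem \ref{main} has the following consequences, where $\mathcal G^r_d\to\M_g$ is the universal variety of linear series.

\begin{teo}\label{series}
Over $\M_g\setminus\Ob_g$, every nonempty $\mathcal G^r_d$ is smooth of pure dimension $3g-3+\rho$, and it is irreducible if $\rho\geq1$. If $[C]\notin\Ob_g$, then $H^1(N_C)=0$ for every projective embedding of $C$. In particular, Harris' conjecture holds with $\beta(g)=g/3-1$, and the components in question are generically smooth.
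\end{teo}

\begin{teo}\label{spin}
Let $r\geq2$ and $e=\binom{r+1}{2}$. Over $\M_g\setminus\Ob_g$, the locus $\Sp^r_g$ is normal, of pure codimension $e$, and singular exactly along $\Sp^{r+2}_g$. If $g\geq 3e+2$, every component of $\Sp^r_g$ has codimension $e$. If $g\geq10e+4$, then $\Sp^r_g$ is irreducible.
\end{teo}

Only the constants can be improved. Let $g\geq5$ and let $A$ be a pencil of degree $k=\lfloor (g+3)/4\rfloor$, with sections $s_0,s_1$. Riemann--Roch gives $0\neq\sigma\in H^0(\omega_C\otimes A^{-4})$, and the tensor
$$\big(s_0(x)s_1(y)-s_1(x)s_0(y)\big)^2\sigma(y)$$
shows that $A^2$ is obstructed (compare \cite{BF}). So $\Ob_g$ has codimension at most $g/2+2$. Likewise, for $2r+1\leq g\leq e+1$, hyperelliptic curves give a subvariety of $\Sp^r_g$ of codimension $g-2<e$. We do not determine the best constants.

The proof has two parts. First we show that, for $g\geq3c+3$, every subvariety of codimension $c$ in $\M_g$ specializes to a chain of rational curves with tails of genus one and three. This uses homological stability, much as Edidin used Harer's results on the homology of $\M_g$. It also uses an obstruction in the infinitesimal neighbourhood of a boundary divisor, similar in spirit to Keel's example of a nef and big line bundle that is not semiample \cite{Ke}. Then we show that such chains are not limits of curves in $\Ob_g$. This part is modelled on the proof of Petri's theorem by Eisenbud and Harris \cite{EH1}, and the tails of genus three are handled with the transversality theorem of Mukhin, Tarasov and Varchenko \cite{MTV}.

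We work over $\mathbb C$, treat moduli spaces as smooth stacks, and take homology with rational coefficients. Subvarieties are closed and irreducible.

\section{Preliminary results}

We recall the deformation-theoretic meaning of $\mu_L$.

\begin{fact}\label{fact}
Suppose that $\mu_L$ is injective.
\begin{enumerate}
\item[(a)] $\mathcal G^r_d$ is smooth of dimension $3g-3+\rho$ at every point $(C,L,V)$. If $V$ embeds $C$, then $H^1(N_C)=0$.
\item[(b)] If $L$ is a theta characteristic, there is a submersion from a neighbourhood of $[C,L]$ in $\Sp_g$ to the space of skew-symmetric matrices of size $h^0(L)$, under which $h^0$ corresponds to the corank.
\end{enumerate}
\end{fact}

For the first assertion see \cite[Ch.~XXI, \S5]{ACG}. The second follows by tensoring $0\to N_C^\vee\otimes L\to V\otimes\mathcal O_C\to P^1(L)\to0$ with $L'$, which embeds $H^1(N_C)^\vee$ in $\ker\mu_L$. The skew-symmetric model in (b) comes from \cite{H1}. By Nagaraj \cite{Na}, its differential is dual to the Gaussian map $\wedge^2H^0(L)\to H^0(\omega_C^2)$, which is the restriction of $\mu_L$.

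Our first goal is to show that subvarieties of small codimension are visible in cohomology.

\begin{lem}\label{pencil}
Let $C$ be nonhyperelliptic and let $N\subset H^0(\omega_C^2)$ be a subspace of dimension at most $g-2$. There is a base point free pencil $U\subset H^0(\omega_C)$ such that $N\cap U\cdot H^0(\omega_C)=0$.
\end{lem}

\begin{proof}
Let $\alpha\in H^0(\omega_C)$ be general, with zeros $y_1,\dots,y_{2g-2}$. A nonzero quadratic differential is divisible by only finitely many differentials up to scalars, and $\dim\mathbb PN<g-1$. So $\alpha$ divides no nonzero $q\in N$. For such a $q$, the numbers $q_i=\operatorname{Res}_{y_i}(q/\alpha)$ have sum zero and are not all zero.

Evaluation at the $y_i$ gives linear forms $\ell_i$ on $\mathbb P^{g-2}=\mathbb P(H^0(\omega_C)/\alpha)$. By the general position theorem they define a normal crossing divisor $D$. The section $\vartheta_q=\sum q_i\,d\log\ell_i$ of $\Omega^1(\log D)$ has no zero on a hyperplane $\ell_i=0$ with $q_i\neq0$. Hence it has finitely many zeros. As $\dim\mathbb PN<g-2$, there is a point $[\beta]\notin D$ at which no $\vartheta_q$ vanishes.

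Put $U=\langle\alpha,\beta\rangle$. If $0\neq q=\alpha a+\beta b\in N$, then for every $\gamma\in H^0(\omega_C)$
$$\sum_i q_i\,\frac{\gamma}{\beta}(y_i)=\sum_i\operatorname{Res}_{y_i}\frac{b\gamma}{\alpha}=0 .$$
This says that $\vartheta_q$ vanishes at $[\beta]$, a contradiction.
\end{proof}

\begin{prop}\label{class}
A subvariety $Z\subset\M_{g,m}$ of codimension $c\leq g-3$ has nonzero class in $H^{2c}(\M_{g,m})$.
\end{prop}

\begin{proof}
The class $\Gamma=\lambda_g\lambda_{g-1}\psi_1\cdots\psi_m$ vanishes on the normalization of every boundary divisor of $\Mb_{g,m}$. For the divisors of rational tails this is due to the factor $\psi_1\cdots\psi_m$, and for the others to the factor $\lambda_g\lambda_{g-1}$ \cite{Fab}. If $[Z]=0$, then $[\overline Z]$ is a sum of classes pushed forward from these normalizations \cite[8.2.8]{De}, so $\Gamma\cdot[\overline Z]=0$. We show that this product is not zero.

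The cotangent space of Siegel space $\mathbb H_g$ is $\Sym^2E$, where $E$ is the Hodge bundle with its invariant metric. For a $2$-plane $U\subset E$, let $\eta_U$ be a unit generator of the top exterior power of the $(2g-1)$-dimensional space $U\cdot E\subset\Sym^2E$. Let $\Omega$ be the average over all $U$ of the positive forms $i\,\eta_U\wedge\overline\eta_U$. It is a nonzero invariant form.

The algebra $R_g$ of invariant forms on $\mathbb H_g$ is the cohomology ring of the Lagrangian Grassmannian. The squarefree monomials in the Chern forms $\lambda_1,\dots,\lambda_g$ are a basis, $\lambda_g^2=0$, and $R_g/(\lambda_g)=R_{g-1}$ (see \cite{vdG}). Now $\Omega$ vanishes on $\mathbb H_1\times\mathbb H_{g-1}$, because the image of $U\cdot E$ in the cotangent space of this product has dimension at most $1+(2g-3)$. Restricting to $\mathbb H_{g-1}$ gives $\Omega=\lambda_gQ$, with $Q\in R_{g-1}$ of degree $g-1$. Restricting to the product gives $\lambda_{g-1}Q=0$ in $R_{g-1}$. Therefore $\Omega$ is a nonzero multiple of $\lambda_g\lambda_{g-1}$.

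Let $H$ be ample on $\Mb_{g,m}$ and put $n=\dim Z-(2g-1)\geq m$. The general curve $C$ of $Z$ is nonhyperelliptic. Apply Lemma \ref{pencil} to the conormal space of the image of $Z$ in $\M_g$. By the base point free pencil trick, $U\cdot E$ injects into $H^0(\omega_C^2)$, hence into the cotangent space of $Z$. Thus $\int_Z\Omega\wedge H^n>0$. Chern forms of the Hodge metric compute the Chern classes of the extended Hodge bundle \cite{Mu,Ko}, so
$$\lambda_g\lambda_{g-1}H^n\cdot[\overline Z]\neq0.$$

Since the Hodge bundle is nef, the product of $\lambda_g\lambda_{g-1}$ with nef divisors is nonnegative on effective cycles \cite{FL2}. In particular the number above is positive. Each $\psi_i$ is nef, and is big on every subvariety meeting $\M_{g,m}$ (\cite[\S4]{Ke}, \cite[Theorem 0.9]{GKM}). So on $\overline Z$ it is the sum of a positive multiple of $H$ and an effective $\mathbb Q$-divisor. Replacing $m$ factors $H$ by the $\psi_i$, one at a time, gives $\Gamma H^{n-m}\cdot[\overline Z]>0$.
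\end{proof}

For the rest of this section, $Z\subset\M_{g,m}$ is a subvariety of codimension $c\geq1$, and $g\geq3c+3$. Put $h=g-3$, let
$$\iota:\M_{h,m+1}\times\M_{3,1}\to\Mb_{g,m}$$
be the map gluing the last marked point $x\in C$ to the marked point of a tail $(T,p)$, and put $Y=\iota^{-1}(\overline Z)$. As $\overline Z$ is not contained in the boundary, $Y$ has pure codimension $c$.

\begin{lem}\label{onto}
The projection $Y\to\M_{3,1}$ is surjective.
\end{lem}

\begin{proof}
Fix $(T,p)$. By Proposition \ref{class}, some class in $H_{2c}(\M_{g,m})$ pairs nontrivially with $[Z]$. We use Harer's stability theorem in the range of Boldsen and Randal-Williams (\cite[Theorems 1.1 and 1.2]{Wa} and the extension to punctures stated after them). It says that, in degrees at most $2h/3$, the homology of the mapping class group of genus $h$ with $m$ punctures and one boundary circle surjects onto that of $\M_{g,m}$. Since $2c\leq 2h/3$, our class is represented by plumbing $T$ to a compact cycle of pointed curves of genus $h$ with a nonzero tangent vector at $x$. Letting the plumbing parameter tend to zero, we get a homologous cycle of $\Mb_{g,m}$ supported on $\iota(\M_{h,m+1}\times\{(T,p)\})$. It must meet $\overline Z$.
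\end{proof}

The next lemma shows that the conditions defining $Y$ must involve the tail.

\begin{lem}\label{mixed}
Some component of $Y$ is not of the form $Z_1\times\M_{3,1}$ and has image of codimension at most one in $\M_{3,1}$.
\end{lem}

\begin{proof}
Suppose not. Then over an open set $\mathcal U\subset\M_{3,1}$, whose complement has codimension at least two, we have $Y=Z_1\times\mathcal U$. Here $Z_1$ has pure codimension $c$ and is nonempty by Lemma \ref{onto}. We will construct a holomorphic family of affine or projective connections on all curves of genus three.

Let $\mathcal D$ be a small Kuranishi space at a general point of a component of $Z_1$. Choose coordinates $(u,z_1,\dots,z_c)$ on $\mathcal D$ with $Z_1=\{z_1=\dots=z_c=0\}$, and a holomorphic family of local coordinates $\zeta$ centred at $x$. Let $w$ be a holomorphic family of local coordinates centred at $p$, over a small chart of $\mathcal U$ with parameter $\sigma$. Plumbing by $\zeta w=t$ gives a chart $\Phi_w$ of $\Mb_{g,m}$ with coordinates $(u,z,\sigma,t)$.

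In this chart $\overline Z$ has pure codimension $c$ and meets $t=0$ exactly in $z=0$. So it is a finite branched cover of the space of the variables $(u,\sigma,t)$. The mean of $z_1$ over the sheets is holomorphic, and we write it as
$$A_1(w)\,t+A_2(w)\,t^2+\cdots ,$$
where the $A_k(w)$ are holomorphic functions of $(u,\sigma)$.

Let $\eta_k$ be the vector field on $\mathcal D$ given by the Kodaira--Spencer class of $\zeta^{1-k}\partial_\zeta$ on a small circle around $x$. Thus $\eta_1$ moves the point $x$, and $\eta_2$ is the Schiffer variation at $x$. We claim that, with a suitable sign convention for $\eta_k$,
\begin{equation}\label{rule}
A_k(aw)=a^{-k}A_k(w),\qquad A_k(w+\gamma w^{k+1}+\cdots)=A_k(w)+\gamma\,\eta_k(z_1)|_{Z_1}.
\end{equation}
Here $a\neq0$, $\gamma$ and the higher coefficients may depend holomorphically on $\sigma$.

The first formula is clear. For the second, join $w$ to $\widetilde w=w+\gamma w^{k+1}+\cdots$ by a segment of coordinates $w_s$. The derivative of the gluing with respect to $s$ is the vector field
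$$(\gamma w_s^{k+1}+\cdots)\,\partial_{w_s}=-\big(\gamma t^k\zeta^{1-k}+O(t^{k+1})\big)\,\partial_\zeta$$
on a fixed circle $|\zeta|=\varepsilon$. The Kodaira--Spencer class of a vector field on this circle depends holomorphically on all parameters, including at $t=0$, where it deforms only the pointed curve $C$. Integrating in $s$, we see that the transition from $\Phi_w$ to $\Phi_{\widetilde w}$ is, modulo $t^{k+1}$, the displacement of $(u,z)$ by $\gamma t^k\eta_k$.

Near a general point of $t=0$, our cover is branched at most along $t=0$. Its sheets are therefore given by holomorphic functions $z=\varphi(u,\sigma,t^{1/N})$ vanishing at $t=0$. Changing $(u,\sigma)$ by $O(t^k)$ and $t$ by $O(t^{k+1})$ changes $\varphi$ by $O(t^{k+1/N})$. So on every sheet the coefficient of $t^k$ in $z_1$ increases by $\gamma\,\eta_k(z_1)|_{Z_1}$. This proves (\ref{rule}) at general points, and hence everywhere by continuity.

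\emph{Case 1: $\eta_1$ is not tangent to $Z_1$.} We may assume $\eta_1(z_1)\neq0$. Fix $u$. By (\ref{rule}), the equation $A_1(w)=0$ singles out a $2$-jet of a coordinate up to scaling at every $(T,p)\in\mathcal U$. This is a holomorphic section of an affine bundle, so it extends to $\M_{3,1}$ by Hartogs' theorem. On each $T$ it is a holomorphic affine connection, which contradicts $\deg\omega_T\neq0$.

\emph{Case 2: $\eta_1$ is tangent to $Z_1$.} Then $Z_1$ is locally pulled back from $\M_{h,m}$, and we take the $z_i$ to be pulled back too. A nonzero quadratic differential does not vanish at a general point $x$, so we may assume $\eta_2(z_1)\neq0$. We also take $\zeta=\zeta_0-\xi$, where $\zeta_0$ is a coordinate independent of $x$ and $\xi=\zeta_0(x)$ is one of the variables $u$.

For $\widetilde w=w/(1+\gamma w)$ we have $t/w=t/\widetilde w-\gamma t$. So the transition is exactly $\xi\mapsto\xi-\gamma t$, and
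$$A_2(\widetilde w)=A_2(w)+\gamma\,\partial_\xi A_1(w).$$
By (\ref{rule}), $A_1(w)\,dw$ is independent of $w$. Hence, for fixed $u$, the covectors $\partial_\xi A_1(w)\,dw$ define a holomorphic relative differential on $\mathcal U$. Expand it along $T$ near $p$ as $(b_0(w)+b_1(w)w+\cdots)\,dw$. Then $b_0=\partial_\xi A_1$ and $b_1(\widetilde w)=b_1(w)+2\gamma b_0(w)$.

It follows that $A_2-\frac12b_1$ is invariant under $w\mapsto w/(1+\gamma w)$. It is homogeneous of degree $-2$ under scaling, and it increases by $\gamma\,\eta_2(z_1)$ under $w\mapsto w+\gamma w^3+\cdots$. So its vanishing singles out a $3$-jet of a coordinate up to M\"obius transformations. By Hartogs' theorem we obtain a holomorphic family of projective connections over $\M_3$.

Its difference from the Fuchsian projective connection is a $(1,0)$-form on $\M_3$. By Zograf and Takhtajan \cite{ZT}, the $\overline\partial$ of this form is a nonzero multiple of the Weil--Petersson form. This contradicts Stokes' theorem, because $\M_3$ contains complete curves.
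\end{proof}

\section{The main result}

A smooth pointed curve $(T,p)$ is an \emph{admissible tail} if it has genus one, or if it has genus three and $\omega_T\not\cong\mathcal O_T(4p)$. The excluded locus in $\M_{3,1}$ consists of hyperflexes and hyperelliptic Weierstrass points. It has codimension two and is finite over its image in $\M_3$. A \emph{comb} is a stable curve obtained by attaching admissible tails to a chain of smooth rational curves, in such a way that each rational component has exactly three nodes. Every rational component of a comb meets a tail.

\begin{prop}\label{comb}
If $Z\subset\M_g$ is a subvariety of codimension $c$ and $g\geq3c+3$, then $\overline Z$ contains a comb.
\end{prop}

\begin{proof}
Consider more generally $Z\subset\M_{g,m}$, with $c\geq1$ and $g\geq3c+3$. Let $Y_0$ be a component as in Lemma \ref{mixed}, and let $(C_0,T_0)$ be a general point of it. Then $T_0$ is admissible, and there is an admissible $T_1$ with $(C_0,T_1)\notin Y_0$.

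There is a complete irreducible curve $B\subset\M_{3,1}$ of admissible tails through $T_0$ and $T_1$. Indeed, the Satake boundary of $\M_3$ has codimension two, so some complete irreducible curve in $\M_3$ contains their images and a general point. The complete surface over it in $\M_{3,1}$ has only finitely many nonadmissible points, and we choose $B$ on this surface avoiding them.

A component of $Y_0\cap(\M_{g-3,m+1}\times B)$ through $(C_0,T_0)$ has dimension at least $\dim\M_{g-3,m+1}+1-c$. Its projection to $\M_{g-3,m+1}$ is proper and has a finite fibre over $C_0$. So its image is a subvariety $Z'$ of codimension at most $c-1$. Every curve in $Z'$ becomes a curve in $\overline Z$ after attaching a suitable tail from $B$. Since $B$ is complete, the same holds for every curve in $\overline{Z'}$.

The inequality $g\geq3c+3$ passes to $Z'$. Starting with $m=0$, after $k\leq c$ steps we reach codimension zero. Thus every curve in $\Mb_{g-3k,k}$ becomes a curve in $\overline Z$ after attaching suitable admissible tails at its marked points. Apply this to a chain of rational curves, with three special points each, carrying $g-3k$ elliptic tails and the $k$ marked points.
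\end{proof}

To show that no comb lies in $\overline{\Ob}_g$ we need two lemmas. In the first, a zero of order $n$ counts as a pole of order $-n$.

\begin{lem}\label{tail}
Let $(T,p)$ be an admissible tail, and let $M,M'$ be line bundles of degree $g(T)$ with $M\otimes M'\cong\omega_T(2p)$. Let $n_1<n_2<\cdots$ and $n'_1<n_2'<\cdots$ be the pole orders at $p$ of their sections over $T\setminus\{p\}$. After possibly exchanging $M$ and $M'$,
$$n'_1\geq-2,\qquad n_3\geq2,\qquad n_1+n_2\geq-3 .$$
\end{lem}

\begin{proof}
In genus one, $n_1,n_1'\geq-1$, $n_2=1$ and $n_3=2$. In genus three, $M$ and $M'$ are not both $\mathcal O(3p)$, so assume $M'\not\cong\mathcal O(3p)$. Then $n_1'\geq-2$. Moreover $M(p)\not\cong\omega_T$, so $h^0(M(p))=2$ and $n_3\geq2$. Finally $n_1\geq-3$ and $n_2\geq-1$. Equality in both would give $M\cong\mathcal O(3p)$ and $h^0(2p)=2$, hence $\omega_T\cong\mathcal O(4p)$.
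\end{proof}

Let $V$ and $V'$ be finite-dimensional spaces of rational sections of line bundles $M$ and $\omega\otimes M^{-1}$ on a smooth curve, and let $0\neq\phi\in V\otimes V'$. Using a coordinate centred at a point $q$ and a rational trivialization of $M$, expand
$$\phi=\sum c_{ab}\,x^ay^b\,\frac{dy}{y}.$$
The \emph{level} $\nu_q(\phi)$ is the least $a+b$ with $c_{ab}\neq0$. It does not depend on the choices. The terms with $a+b=\nu_q(\phi)$ make up the \emph{initial form}. We will use three properties.
\begin{enumerate}
\item[(L1)] Each monomial of the initial form is the product of the initial terms of an element of $V$ and an element of $V'$. To see this, take bases with distinct orders at $q$.
\item[(L2)] If $\operatorname{Res}_q(ss')=0$ for all $s\in V$ and $s'\in V'$, then $\nu_q(\phi)\neq0$. This follows from (L1).
\item[(L3)] If $\phi$ vanishes to order $m$ along the diagonal, its initial form is divisible by $(x-y)^m$. Hence it has at least $m+1$ terms.
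\end{enumerate}

\begin{lem}\label{line}
Let $V,V'$ be finite-dimensional spaces of rational functions on $\mathbb P^1$, regular outside $\{0,1,\infty\}$. Let $a_1<a_2<\cdots$ be the orders at $1$ of the elements of $V$. Let $0\neq f\in V\otimes V'$, and assume:
\begin{enumerate}
\item[(i)] $ss'\,dx$ has no residues, for all $s\in V$ and $s'\in V'$;
\item[(ii)] $f(x,y)\,dy$ has positive level at $0$, $1$ and $\infty$;
\item[(iii)] $\ord_1s'\geq-2$ for all $s'\in V'$, and $a_3\geq2$, $a_1+a_2\geq-3$ whenever these are defined.
\end{enumerate}
Then $f$ does not vanish doubly along the diagonal.
\end{lem}

\begin{proof}
Suppose that $f$ vanishes to order exactly $m\geq2$ along the diagonal. The hypotheses pass to subspaces, so we may write $f=\sum_{i=1}^ks_i(x)s'_i(y)$, where the $s_i$ and $s_i'$ are bases of $V$ and $V'$. We first show that the linear series $V'$ is unramified outside $\{0,1,\infty\}$. Put $G=(y-1)^2V'$, which is a space of Laurent polynomials.

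\emph{Step 1: the ramification of $G$ at $1$.} By (ii), all monomials of $f$ have total degree $\geq0$ in the expansion at $(0,0)$, and total degree $\leq-2$ in the expansion at $(\infty,\infty)$. Let $e\geq0$ be the least total degree at $(1,1)$. The restriction of $f/(x-y)^m$ to the diagonal is a nonzero rational function. It has order $\geq-m$ at $0$, order $\geq e-m$ at $1$, order $\geq m+2$ at $\infty$, and no other poles. Hence $m\geq e+2$.

By (L3), the initial form at $1$ contains at least $e+3$ monomials $(x-1)^a(y-1)^{e-a}$. By (L1) and (iii), $a$ lies in $\{a_1,a_2\}\cup\{2,\dots,e+2\}$. So $a_2\leq1$ and all these values occur. Put $\alpha=-a_1$ and $\beta=1-a_2$, so that $\alpha\geq\beta\geq0$ and $\alpha+\beta\leq4$. By (L1), the vanishing orders of $G$ at $1$ include
$$0,\dots,e,\quad e+1+\beta,\quad e+2+\alpha .$$
By (i), they include neither $\beta$ nor $\alpha+1$. Thus $\beta\geq e+1$ and $\alpha\neq e+\beta$, which leaves three cases:
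\begin{center}
\begin{tabular}{c|c|c}
$(e,\alpha,\beta)$ & orders that occur & orders that do not\\ \hline
$(0,2,1)$ & $0,2,4$ & $1,3$\\
$(0,3,1)$ & $0,2,5$ & $1,4$\\
$(1,2,2)$ & $0,1,4,5$ & $2,3$
\end{tabular}
\end{center}
The ramification weight is the number of pairs $0\leq i<j$ such that $j$ is an order and $i$ is not. In each case it is at least $\alpha+\beta$. In the second case, one of the pairs $(1,3)$ and $(3,5)$ supplies the fourth contribution.

\emph{Step 2: the total ramification of $G$ on $\mathbb C^*$.} Write $(y-1)^2f=\sum_j\sigma_j(x)y^j$. The $\sigma_j$ span $V$, and satisfy $\ord_0\sigma_j\geq-j$ and $\deg\sigma_j\leq-j$, where $\deg=-\ord_\infty$. Let $S_{\leq j}$ and $S_{>j}$ be the spans of the $\sigma_i$ with $i\leq j$ and $i>j$, and put $E_j=S_{\leq j}\cap S_{>j}$.

We have $G=\{\sum_j\ell(\sigma_j)y^j:\ell\in V^\vee\}$. So $\dim S_{\leq j}$ is the number of orders of $G$ at $0$ that are $\leq j$, and $\dim S_{>j}$ is the number of degrees of $G$ that are $>j$. The number of zeros of the Wronskian of $G$ in $\mathbb C^*$ is the sum of the degrees minus the sum of the orders at $0$. It therefore equals
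$$\sum_j(\dim S_{\leq j}+\dim S_{>j}-k)=\sum_j\dim E_j .$$

Choose $f_1,f_2\in V$ of orders $a_1,a_2$ at $1$. Every $s\in E_j$ is congruent to a unique $c_1f_1+c_2f_2$ modulo functions vanishing doubly at $1$. We have $\ord_0s\geq-j$ and $\deg s\leq-j-1$. So a nonzero $s\in E_j$ has a pole at $1$, and $s\mapsto(c_1,c_2)$ is injective. For $i=j,j+1$, the differential $s\,x^i(x-1)^{-2}dx$ is regular away from $1$, so its residue at $1$ vanishes. Put
$$p_l(i)=\operatorname{Res}_1\big(f_l\,x^i(x-1)^{-2}dx\big),\qquad l=1,2.$$
Then $\dim E_j$ is at most the corank of the matrix
$$\begin{pmatrix}p_1(j)&p_2(j)\\p_1(j+1)&p_2(j+1)\end{pmatrix}.$$
The $p_l$ are polynomials of the distinct degrees $\alpha+1$ and $\beta$. Hence the determinant is a nonzero polynomial in $j$ of degree $\alpha+\beta$, and $\sum\dim E_j\leq\alpha+\beta$. By Step 1, all the ramification of $G$ in $\mathbb C^*$ lies at $1$. So $V'$ is unramified outside $\{0,1,\infty\}$.

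\emph{Step 3: a first order deformation of $V'$.} Let $D$ be the smallest divisor supported on $\{0,1,\infty\}$ such that $V'\subset H=H^0(\mathcal O(D))$. The vanishing sequences of $V'$ at these three points define three Schubert varieties in the Grassmannian of $k$-planes in $H$. By Step 2 and the Pl\"ucker formula, their codimensions add up to the dimension of the Grassmannian. The theorem of Mukhin, Tarasov and Varchenko \cite{MTV} states that such an intersection, taken at distinct real points, is reduced and finite. So there is no nonzero map $V'\to H/V'$ tangent to all three.

For $s'\in V'$ put
$$Ps'=\sum_is'_i\int s_is'\,dx .$$
By (i) the primitives are rational, so $Ps'$ is a rational function, well defined modulo $V'$. At a point $q\in\{0,1,\infty\}$, choose the primitives whose Laurent expansions at $q$ have no constant term. Integrating $f(x,y)s'(x)$ term by term in $x$ and setting $x=y$, we obtain from (ii) that $\ord_qPs'>\ord_qs'$. Thus $P$ maps $V'$ to $H/V'$ and is tangent to the three Schubert varieties.

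Now take a general point $q$, and choose the primitives vanishing at $q$. The initial term of $f$ at $(q,q)$ is a nonzero multiple of $(x-y)^m$, and $\int_0^y(x-y)^mx^n\,dx$ is a nonzero multiple of $y^{m+n+1}$. So $\ord_qPs'=\ord_qs'+m+1$. If $s'$ has maximal order at $q$, then $Ps'\notin V'$. Hence $P\neq0$, a contradiction.
\end{proof}

\begin{prop}\label{nocomb}
The closure of $\Ob_g$ in $\Mb_g$ contains no comb.
\end{prop}

\begin{proof}
Suppose it does. After a base change we get a family $\mathcal X$ over a disc with parameter $t$, with smooth total space, whose central fibre $X$ is a comb with chains of rational curves inserted at the nodes. Its generic fibre carries a line bundle $L$ and a nonzero tensor $\phi\in H^0(L)\otimes H^0(L')$ vanishing doubly along the diagonal.

Extend $L$ to $\mathcal L$ on $\mathcal X$, and put $\mathcal L'=\omega_{\mathcal X}\otimes\mathcal L^{-1}$, where $\omega_{\mathcal X}$ is the relative dualizing sheaf. Twisting by components of $X$, we arrange that $\mathcal L$ has degree $g(T)$ on each tail $T$ and degree zero on each inserted curve.

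For a component $W$ of $X$, the sections of $L$ regular at the generic point of $W$ form a lattice in $H^0(L)$. Its reduction modulo $t$ is a space $V_W$ of rational sections of $\mathcal L|_W$, regular away from the nodes. Define $V'_W$ similarly. Multiplying $\phi$ by a suitable power of $t$ and reducing, we get $0\neq\phi_W\in V_W\otimes V'_W$, which vanishes doubly along the diagonal.

The product of a section of $L$ and a section of $L'$ is a holomorphic differential on the smooth fibres, and all vanishing cycles are separating. So products of elements of $V_W$ and $V'_W$ have no residues. By (L2), the level of $\phi_W$ at a node is never zero.

Let $q=W\cap W'$ be a node. Let $\zeta\zeta'=t$ be a local equation, with $\zeta$ the coordinate on $W$, and trivialize $\mathcal L$ near $q$. Expand $\phi=\sum c_{ab}(t)\,x^ay^b\,dy/y$, where $x,y$ are copies of $\zeta$. Then $\phi_W$ consists of the terms minimizing $\ord_tc_{ab}$. Likewise $\phi_{W'}$ consists of the terms minimizing $\ord_tc_{ab}+a+b$, with the exponents negated. The value of $a+b$ on a term of the second kind is at most its value on a term of the first kind. Hence
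$$\nu_q(\phi_W)+\nu_q(\phi_{W'})\geq0 .$$
So at each node the level is positive on at least one branch. The dual graph of $X$ is a tree, and has more vertices than edges. Therefore some component $W$ has positive level at all its nodes. We exclude each type of component in turn.

\emph{A rational component with two nodes.} Put the nodes at $0$ and $\infty$. Then $\phi_W$ is a Laurent polynomial times $dy/y$. Its levels are the least total degree and minus the greatest total degree, which cannot both be positive.

\emph{A tail $(T,p)$.} Apply Lemma \ref{tail} to $M=\mathcal L|_T$ and $M'=\mathcal L'|_T(p)$. By (L1), each term of the initial form corresponds to a pair $(i,j)$ with $-n_i-n'_j-1=\nu_p(\phi_T)\geq1$. Since $n'_j\geq-2$, we get $n_i\leq0$, so $i\leq2$. Thus there are at most two terms, contrary to (L3).

\emph{A rational component with three nodes.} Put the nodes at $0,1,\infty$, with $1$ leading to a tail $(T,p)$ through a possibly empty chain of inserted curves. Trivialize $\mathcal L|_W$ on $\mathbb A^1$, and use this trivialization and $dy$ to regard $V_W$ and $V'_W$ as spaces of functions. Conditions (i) and (ii) of Lemma \ref{line} hold.

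To check (iii) we use the compatibility inequalities for limit linear series \cite[\S2]{EH2}. In terms of the fixed extension $\mathcal L$, they say that the $i$-th smallest vanishing order on one branch of a node is at least the $i$-th smallest pole order on the other branch. On an inserted curve the sections are Laurent polynomials, so the $i$-th smallest pole order at one node is at least the $i$-th smallest vanishing order at the other. Following the chain from $T$ to $W$, we find that the $i$-th smallest order of $V_W$ at $1$ is at least $n_i$.

In the same way, the $i$-th smallest order of $V'_W$ at $1$, as sections of $\mathcal L'$, is at least $n'_i+1$. As $\mathcal L'|_W$ is generated there by $dy/(y-1)$, the corresponding functions have $i$-th smallest order at least $n'_i$. Now Lemma \ref{tail} gives (iii), after possibly exchanging the two factors; this exchange preserves (i) and (ii). So $\phi_W$ contradicts Lemma \ref{line}.
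\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be a component of $\Ob_g$, of codimension $c$. If $g\geq3c+3$, then $\overline Z$ contains a comb by Proposition \ref{comb}. This contradicts Proposition \ref{nocomb}. Hence $g\leq3c+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{series}]
Smoothness, the dimension and the vanishing of $H^1(N_C)$ follow from Fact \ref{fact}(a). If $\rho\geq1$, the proper map $\mathcal G^r_d\to\M_g$ has nonempty connected fibres \cite{FL1}. So the preimage of $\M_g\setminus\Ob_g$ is connected and smooth, hence irreducible. Finally, by Theorem \ref{main}, a subvariety of $\M_g$ of codimension at most $g/3-1$ is not contained in $\Ob_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
Let $n\geq r+1$ with $n\equiv r+1\pmod 2$. The variety of skew-symmetric $n\times n$ matrices of corank at least $r+1$ is normal of codimension $e$, and it is singular exactly where the corank is at least $r+3$. The first assertion now follows from Fact \ref{fact}(b).

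By Theorem \ref{main}, every component of $\Sp^r_g$ therefore has codimension at least $\min\{e,(g-2)/3\}$. Together with Harris' bound, this gives the second assertion.

Let $g\geq10e+4$. The locus $\Sp^r_g$ is nonempty by \cite{B1}. Let $Z_1,Z_2$ be components of it. They have codimension $e$ and lie in the same connected component $\Sp$ of $\Sp_g$. Their classes are nonzero, because their pushforwards to $\M_g$ are nonzero by Proposition \ref{class}. By \cite[Theorem 1.3]{RW}, the ring $H^*(\Sp)$ agrees with $\mathbb Q[\kappa_1,\kappa_2,\dots]$ in the degrees $i$ with $5i\leq2g-7$. This range includes $i=4e$, so $[Z_1]\cdot[Z_2]\neq0$.

Thus $Z_1\cap Z_2$ is nonempty, and it has codimension at most $2e<(g-2)/3$. By Theorem \ref{main} it contains a point not lying over $\Ob_g$. At such a point $\Sp^r_g$ is normal, so $Z_1=Z_2$.
\end{proof}

\end{document}
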